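\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ar}{ar}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\KL}{KL}

\title{Tensor Completion in Partition Rank and the Structure of\\ Biased Polynomials over the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

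\begin{document}
\maketitle

\begin{abstract}
We show that a tensor over a finite field can be completed from its multilinear entries to a tensor of partition rank $O(r)$, provided that its subtensors on pairwise disjoint index sets have analytic rank at most $r$.
We apply this to polynomials of degree $d<p$ over $\F_p$ whose variables are restricted to $\{0,1\}$, or to any other set $S\subseteq\F_p$.
If such a polynomial has bias $\eps$ on $S^n$, then up to an additive constant it agrees on $S^n$ with a sum of $O(\log\frac1\eps)$ products of polynomials of lower degree.
This is optimal, and it settles the quantitative form of the equidistribution theorem of Gowers and Karam.

Our main tool is a nonlinear Schur complement, applied repeatedly, which halves the rank of the unexplained part of the tensor in each round.
\end{abstract}

\section{Introduction}

Suppose that we evaluate a polynomial $P$ of degree $d$ over $\F_p$ at a uniformly random point of $S^n$, where $S\subseteq\F_p$ is an alphabet such as $\{0,1\}$, and that the result is noticeably far from uniform.
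We measure this by the \emph{bias} $|\E_{x\in S^n}\omega^{P(x)}|$, where $\omega=e^{2\pi i/p}$.
We would like to explain the bias by writing $P$ in terms of as few polynomials of lower degree as possible.

When $S=\F_p$, a theorem of Green and Tao \cite{GT09} says that boundedly many suffice.
The usual route to good bounds is to pass to the tensor of top-degree coefficients and show that it has small partition rank.
On the hypercube this fails, because $x_i^2=x_i$ there, and so the values of $P$ carry no information about tensor entries with a repeated index.
For example, $\sum_{i\ne j}x_ix_j$ is a quadratic form of rank at least $n-1$ when $p$ is odd, yet on $\{0,1\}^n$ it is a function of $\sum_i x_i$.
Its structure appears only when the diagonal is filled in correctly.

Gowers and Karam \cite{GK22} proved that a polynomial which is biased on $S^n$ always agrees on $S^n$ with one of bounded rank.
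They left open the correct dependence of the rank on the bias.
In this paper we determine it.

Schramm and Weitz \cite{SW15} met the same missing entries in the moments of product mixtures.
They treat the entries with repeated indices as erasures in a low-rank tensor, and recover them by recursing on slices down to matrix completion, under an incoherence assumption.
We take up their completion problem for partition rank, where the slices need not have low matrix rank and incoherence is not given.

\subsection{Our Results}

Our main result bounds the rank linearly in the logarithm of the inverse bias.

\begin{theorem}\label{thm:poly}
Let $p$ be a prime, let $2\le d<p$, and let $S\subseteq\F_p$ be nonempty.
Let $P\in\F_p[x_1,\dots,x_n]$ have degree at most $d$ and bias at least $\eps>0$ on $S^n$.
Then
\[
P(x)=c+\sum_{l=1}^{\ell}G_l(x)H_l(x)\quad\text{for all }x\in S^n,\qquad \ell\le C_{p,d}\log\tfrac1\eps,
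\]
where $c\in\F_p$, each $G_l$ and $H_l$ has degree less than $d$, and $\deg G_l+\deg H_l\le d$.
\end{theorem}

\begin{remark}
The bound is optimal up to the constant.
On the hypercube, $\sum_{l\le m}x_{l,1}\cdots x_{l,d}$ has bias at least $(1-2^{1-d})^m$.
Suppose it has a representation with $\ell$ products.
Comparing the coefficients of $x_{l_1,1}\cdots x_{l_d,d}$ shows that the diagonal tensor of size $m$ has partition rank at most $2^d\ell$.
That tensor has analytic rank $\Omega(m)$, so $\ell=\Omega(m)$.
\end{remark}

Theorem~\ref{thm:poly} rests on a completion theorem.
An entry $T(i_1,\dots,i_d)$ is \emph{multilinear} if its indices are distinct.
A \emph{completion} of $T$ is any tensor with the same multilinear entries.
The two notions of rank are defined in Section~\ref{sec:ranks}.

\begin{theorem}\label{thm:tensor}
Let $d\ge2$ and $T:[n]^d\to\F_q$.
Suppose that for all pairwise disjoint $B_1,\dots,B_d\subseteq[n]$, the restriction of $T$ to $B_1\times\dots\times B_d$ has analytic rank at most $r$.
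Then $T$ has a completion of partition rank at most $C_{d,q}\,r$.
\end{theorem}

Analytic rank is at most partition rank.
So, in the terminology of Karam \cite{Kar22}, the \emph{essential} and the \emph{disjoint} partition rank agree up to a constant factor over every fixed finite field.

\subsection{Prior Work}

For $S=\F_p$, the first bounds \cite{GT09,KL08} came from regularity arguments and grow extremely fast.
Janzer \cite{Jan20} and Mili\'cevi\'c \cite{Mil19} proved that partition rank is polynomial in analytic rank.
Linear bounds followed for tensors of order three \cite{AKZ21,CM22}, and over fields that are large in terms of the rank \cite{CM23}.
The best general bound we know of is that of Moshkovitz and Zhu \cite{MZ22}, which loses one logarithmic factor.

For a proper subset $S$, Gowers and Karam \cite{GK22} reduce the problem to two statements about tensors.
The first is the relation between partition rank and analytic rank.
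The second is Karam's theorem \cite{Kar22} that essential partition rank is bounded by some function of disjoint partition rank; that paper leaves a linear bound open.
A related completion theorem, for tensors whose fully observed flattening minors of a given size vanish, appears in \cite{DEFM22}.
We know of no earlier linear or nearly linear bound in Theorem~\ref{thm:poly} for general $d$ and $S$, or in Theorem~\ref{thm:tensor} for general $d$.

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Alphabet & Degree & Rank bound\\ \hline\hline
Green \& Tao \cite{GT09} & $\F_p$ & $d<p$ & a function of $\lambda$\\ \hline
Janzer \cite{Jan20}, Mili\'cevi\'c \cite{Mil19} & $\F_p$ & $d<p$ & $\lambda^{O(1)}$\\ \hline
\cite{AKZ21,CM22} & $\F_p$ & $d=3<p$ & $O(\lambda)$\\ \hline
Moshkovitz \& Zhu \cite{MZ22} & $\F_p$ & $d<p$ & $O(\lambda\log\lambda)$\\ \hline
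Gowers \& Karam \cite{GK22} & any $S$ & $d<p$ & a function of $\lambda$\\ \hline
Theorem~\ref{thm:poly} & any $S$ & $d<p$ & $O(\lambda)$\\ \hline
\end{tabular}
\caption{Rank bounds for a polynomial of bias $\eps$, for fixed $p,d$ and large $\lambda=\log\frac1\eps$.}
\end{figure}

\paragraph{The Unrestricted Case.}
If we place the $d$ modes of a tensor on disjoint index sets, Theorem~\ref{thm:tensor} gives the conjectured linear bound on partition rank in terms of analytic rank (see \cite{Lov19,AKZ21}).
We prove this along the way and use none of the bounds above.
That special case is actively studied, and we make no claim of priority for it.
It says nothing about how to choose missing entries, which is our subject.

\paragraph{Restrictions on the Input.}
Like \cite{GK22}, we need $d<p$ for polynomials.
Theorem~\ref{thm:tensor} holds in every characteristic, but its constant is very large and depends on $q$.
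We do not treat infinite fields, or the other ranks studied in \cite{Kar22}.

\paragraph{Sources of Our Techniques.}
Obtaining a decomposition by differentiating at a smooth point is an idea from \cite{CM23,KLP}.
Adjoining kernel vectors of the Jacobian to a singular system is the \emph{deflation} method of numerical algebraic geometry \cite{LVZ06}.
Our contribution to this step is an entropy bound, which shows that a bounded number of deflations gives an almost smooth rational point.
Theorem~\ref{thm:incoh} is a relative of the random restriction theorem of Bri\"et and Castro-Silva \cite{BC22}.
Its proof uses a choice of subspace as in Lampert \cite{Lam24}, and a coupling of Marton \cite{Mar96}.
Section~\ref{sec:poly} follows the outline of the reduction in \cite{GK22}.

\subsection{Organization}
Section~\ref{sec:prelim} collects background and outlines the argument.
Section~\ref{sec:tensor} proves the completion theorem, and Section~\ref{sec:poly} applies it to polynomials.
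Appendix~\ref{app:incoh} proves the statement that takes the place of incoherence.

\subsection{Notation}
We write $\F=\F_q$ and fix a nontrivial additive character $\chi$ of $\F$.
A tensor is identified with its multilinear form.
For $W\subseteq[n]$, the tensor $T\sm W$ is $T$ with every entry that has an index in $W$ set to zero.
Constants named $a$ depend only on $d$.
Constants named $C$ may also depend on $q$ and on stated parameters, but never on $n$ or $T$.
Both kinds may change from line to line.
Relative entropy, in nats, is written $\KL$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Partition Rank and Analytic Rank}\label{sec:ranks}

Let $T$ have order $d\ge2$.
Its \emph{partition rank} $\pr(T)$ is the least number of terms needed to write it as a sum of products $G((i_j)_{j\in A})\,H((i_j)_{j\notin A})$.
Here $\emptyset\ne A\subsetneq[d]$, and $A$ may vary from term to term.
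Its \emph{analytic rank} \cite{GW11} is $\ar(T)=-\log_q\bias(T)$, where for uniformly random arguments
\[
\bias(T)=\E\chi(T(x_1,\dots,x_d))=\Pr[\,T(x_1,\dots,x_{d-1},\cdot)=0\,].
\]
We use three facts from \cite{Lov19} without further comment.
Both ranks are subadditive.
Neither increases when the arguments are composed with linear maps, in particular on passing to a subtensor.
Finally, $\ar(T)\le\pr(T)$.
It follows that deleting one index from one mode changes either rank by at most $1$.

For an $\F$-valued function $h$ of $d$ independent random arguments, $d$ applications of Cauchy--Schwarz give the box inequality
\begin{equation}\label{eq:box}
|\E\chi(h(x_1,\dots,x_d))|^{2^d}\le\E\chi\Big(\sum_{b\in\{0,1\}^d}(-1)^{|b|}h(x_1^{b_1},\dots,x_d^{b_d})\Big),
\end{equation}
where $x_j^0,x_j^1$ are independent copies of $x_j$.
Any summand of $h$ that omits one of the arguments cancels on the right.
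We also use the chain rule for $\KL$, and Gibbs' inequality
\begin{equation}\label{eq:gibbs}
\E_\nu\ln w\le\KL(\nu\|\mu)+\ln\E_\mu w\qquad(w\ge0).
\end{equation}

The next lemma is all the algebraic geometry we need.

\begin{lemma}\label{lem:bezout}
Let $f$ be a system of polynomials of degree at most $D$ in $N$ variables over $\F$, where $1\le D\le q$, and let $J$ be its Jacobian. Then
\[
\sum_{x\in\F^N:\,f(x)=0}(q/D)^{\rank J(x)}\le q^N.
\]
\end{lemma}
\begin{proof}
Work over the algebraic closure, and give an irreducible variety $Z$ the weight $\deg(Z)D^{-\codim Z}$.
Affine space has weight $1$.
By B\'ezout's inequality, intersecting $Z$ with a hypersurface of degree at most $D$ yields components whose total weight is at most that of $Z$.
Imposing the equations one at a time, we see that the components of $\{f=0\}$ have total weight at most $1$.
The same argument with the equations $x_i^q=x_i$ shows that $Z$ has at most $\deg(Z)q^{\dim Z}$ points in $\F^N$.
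Every component through $x$ has codimension at least $\rank J(x)$.
So the sum is at most $\sum_Z\deg(Z)q^{N-\codim Z}(q/D)^{\codim Z}\le q^N$.
\end{proof}

\subsection{Random Boxes}

A \emph{box} is a tuple $B=(B_1,\dots,B_d)$ of pairwise disjoint subsets of $[n]$.
We view it as a partial coloring of the coordinates, and write $B\sm W$ for the result of uncoloring $W$.
The subtensor $T[B]$ on $B_1\times\dots\times B_d$ contains only multilinear entries.

Under the distribution $\mu_{\beta_1,\dots,\beta_d}$, each coordinate independently gets color $j$ with probability $\beta_j$, and is otherwise uncolored.
We write $\mu_\beta$ when all the $\beta_j$ equal $\beta$.
Our measure of progress is
\[
r(T)=\E_{B\sim\mu_\gamma}\ar(T[B]),\qquad\text{where }\gamma=\frac1{d(d+1)}.
\]
It is subadditive, and it does not increase when $T$ is set to zero outside a product set.

\subsection{Matrix Completion and Incoherence}

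For a matrix $M$, Theorem~\ref{thm:tensor} is easy.
Choose a largest nonsingular submatrix $M(I,\Pi)$ with $I\cap\Pi=\emptyset$.
For distinct $i,j\notin I\cup\Pi$, maximality gives
\begin{equation}\label{eq:schur}
M(i,j)=M(i,\Pi)\,M(I,\Pi)^{-1}M(I,j).
\end{equation}
The right side makes sense for $i=j$ too, and so it fills in the diagonal.
The $O(r)$ rows and columns in $I\cup\Pi$ are paid for one at a time.

For tensors, we fit a nonlinear version of \eqref{eq:schur} on one random box.
The formula extends to all entries and has partition rank $O(r)$.
Its error has small analytic rank on a sparse held-out box.
To conclude that the error is small on other boxes, we need to know that its rank is not hidden in a few coordinates.
This is a form of incoherence, and the next theorem says that we can always arrange it by deleting coordinates.

\begin{theorem}\label{thm:incoh}
Let $0<\beta\le\gamma$ and $\xi>0$.
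Let $\nu$ be a distribution on boxes with $\KL(\nu\|\mu_\beta)\le m$ and $\E_{B\sim\nu}\ar(T[B])\le s$.
Then there is $W\subseteq[n]$ with
\[
|W|\le C(s+m)\qquad\text{and}\qquad r(T\sm W)\le as+\xi m.
\]
Here $C=C(d,q,\beta,\xi)$, while $a$ depends only on $d$.
\end{theorem}

It is essential that $a$ depends on neither $\beta$ nor $q$.
The proof, in Appendix~\ref{app:incoh}, is a recursion on slices and does not use Section~\ref{sec:tensor}.

\section{Tensor Completion from Multilinear Entries}\label{sec:tensor}

We first describe one round of the completion, and then show that it can be used to halve $r(T)$.
The entries of $T$ with repeated indices may hold arbitrary values.
Put $D=d-1$, fix an integer $L\ge1$, and set $K=DL$ and $\zeta=3^{-K}/(4L)$.
For now, assume that the field is large enough that
\begin{equation}\label{eq:large}
\theta:=\log_qD\le 3^{-K}/2.
\end{equation}

Let $\cR_k=\F[\tau_1,\dots,\tau_k]/(\tau_1^2,\dots,\tau_k^2)$.
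For $x=(x_1,\dots,x_D)$ with $x_j\in\cR_k^n$, define
\[
f_k(x)=T(x_1,\dots,x_D,\cdot)\in\cR_k^n.
\]
We expand in the basis $\tau_U=\prod_{l\in U}\tau_l$, where $U\subseteq[k]$.
Then $f_k$ is a system of polynomials over $\F$ of degree at most $D$.
Its variables are indexed by $(j,i,U)$ and its equations by $(i,U)$.

A variable \emph{belongs to} a box $B$ if $i\in B_j$, and an equation belongs to $B$ if $i\in B_d$.
Let $f_k^B$ consist of the equations that belong to $B$, with all variables outside $B$ set to zero.
Let $J_k^B$ be its Jacobian. Then
\begin{equation}\label{eq:tangent}
f^B_{k+1}(x+\tau_{k+1}v)=f^B_k(x)+\tau_{k+1}J^B_k(x)v.
\end{equation}

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\begin{construction}[One Round of Completion]\label{con:round}
\textbf{Input:} A tensor $T$ and an integer $0\le k\le K-D$.
\begin{enumerate}
\item Draw $B\sim\mu_\gamma$, and draw $x^0$ uniformly from the zeros of $f_0^B$.
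\item For $l=0,\dots,K-1$, draw $v$ uniformly from $\ker J_l^B(x^l)$ and set $x^{l+1}=x^l+\tau_{l+1}v$.
Let $x$ be $x^k$, padded with zeros outside $B$.
\item Hold out a sub-box $Y$ of $B$, using independent coins.
For $j\le D$, each $i\in B_j$ with $x_j(i)=0$ in $\cR_k$ joins $Y_j$ with probability $\zeta$.
Each $i\in B_d$ joins $Y_d$ with probability $\zeta q^{-2^k}$.
Let $X$ be the rest of $B$.
\item By a fixed rule, choose a largest nonsingular submatrix of $J_k^X(x)$.
Call its set of equations $I$, its set of variables $\Pi$, and its size $\rho$.
\item Let $z$ contain one indeterminate for every variable of $f_k$.
Let $\phi(z)$ be the vector of formal power series without constant terms, supported on $\Pi$, for which $x+z+\phi(z)$ satisfies the equations in $I$.
Put $g(z)=f_k(x+z+\phi(z))$.
\end{enumerate}
\textbf{Output:} The residual tensor $T'$, where $T'(i_1,\dots,i_d)$ is the coefficient of $\prod_{j\le D}z_{(j,i_j,\emptyset)}$ in $g_{(i_d,\emptyset)}(z)$.
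\end{construction}
\end{minipage}}
\medskip

By \eqref{eq:tangent}, each $x^l$ is a zero of $f_l^B$.
The series $\phi$ exists and is unique by the formal implicit function theorem.
The point $x$ is supported on $X$, and $T'$ is determined by $(X,x)$.

\begin{observation}
For $d=2$ and $k=0$, the residual is the ordinary Schur complement.
For larger $d$, expanding at $x^0$ would suffice if the system were smooth there, but it may be very singular.
Step 2 repairs this.
Singularities show up as extra Jacobian rank in later steps, and Lemma~\ref{lem:bezout} limits the total amount of extra rank.
\end{observation}

\begin{lemma}\label{lem:round}
Assume \eqref{eq:large} and let $r=r(T)$. For some $k\le K-D$, the following hold.
\begin{enumerate}
\item[(i)] $\E\pr(T-T')\le2^d3^Kr$.
\item[(ii)] $\E\ar(T'[Y])\le4^dr/L$.
\item[(iii)] Let $\nu_{X,x}$ be the conditional law of $Y$ given $(X,x)$.
There is $\beta\in(0,\gamma]$, depending only on $d,q,L,k$, with $\E\KL(\nu_{X,x}\|\mu_\beta)\le3^Kr\ln q$.
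Here $\mu_\beta$ is taken on the coordinates outside $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Choosing $k$.}
Let $c_l=\E\rank J_l^B(x^l)$.
Let $h_l\ln q$ be the relative entropy of $x^l$ given $B$ with respect to the uniform distribution on the variables of $f_l^B$, averaged over $B$.
The zeros of $f_0^B$ have density $\bias(T[B])$, and each $v$ is uniform on a kernel. So the chain rule gives
\[
h_l=r+c_0+\dots+c_{l-1}.
\]
For each $B$, apply \eqref{eq:gibbs} with $w=(q/D)^{\rank J_l^B}$ on the zeros of $f_l^B$ and $w=0$ elsewhere.
By Lemma~\ref{lem:bezout} the uniform mean of $w$ is at most $1$, and so
\begin{equation}\label{eq:entropy}
(1-\theta)c_l\le h_l.
\end{equation}
In particular $c_l\le2h_l$. By induction, $h_l\le3^lr$ and $c_l\le2\cdot3^lr$.

By \eqref{eq:tangent}, $J^B_{l+1}(x^{l+1})$ is block triangular with two diagonal blocks equal to $J_l^B(x^l)$.
Hence $\Delta_l:=c_{l+1}-2c_l$ is nonnegative.
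By \eqref{eq:entropy} and \eqref{eq:large},
\[
c_0+\sum_{l<K}\Delta_l=c_K-\sum_{l<K}c_l\le r+\theta c_K\le2r.
\]
Since $K=DL$, there is $k\le K-D$ with $\Delta_k+\dots+\Delta_{k+D-1}\le2r/L$. We fix this $k$. Then
\begin{equation}\label{eq:flat}
c_{k+j}-2^jc_k=\sum_{l<j}2^{j-1-l}\Delta_{k+l}\le2^jr/L\qquad(0\le j\le D).
\end{equation}

\textbf{Part (i).}
Expanding the polynomial $f_k$ around $x+z$ gives
\[
g_{(i,\emptyset)}(z)=f_k(x+z)_{(i,\emptyset)}+\sum_{\pi\in\Pi}\phi_\pi(z)\,\psi_{\pi,i}(z)
\]
for some power series $\psi_{\pi,i}$.
Take $i=i_d$ and extract the coefficient that defines $T'$.
The first term gives $T(i_1,\dots,i_d)$.
Each product gives a sum over the sets $A\subseteq[D]$ of modes whose variable is taken from $\phi_\pi$.
The set $A$ is nonempty because $\phi_\pi(0)=0$.
The summand is a function of $(i_j)_{j\in A}$ times a function of the other indices, which include $i_d$.
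So $\pr(T-T')\le2^D\rho$. Since $\E\rho\le c_k\le2\cdot3^Kr$, this proves (i).

\textbf{Part (ii).}
Given $B$ and $x$, fix a largest nonsingular submatrix of $J_k^B(x)$.
Step 3 removes each of its rows and columns with probability at most $\zeta$. Therefore
\begin{equation}\label{eq:loss}
c_k-\E\rho\le2\zeta c_k\le r/L.
\end{equation}

Now condition on $B,x,Y$, and let $N$ be the number of variables of $f_k^B$.
Write $\eta_j=\tau_{k+j}$, and let $\fm$ be the maximal ideal of $\F[\eta_1,\dots,\eta_D]/(\eta_1^2,\dots,\eta_D^2)$.
It has dimension $2^D-1$.
The vector $x^{k+D}-x^k$ lies in
\[
\Omega=\{y\in\fm^N:\ f_k^B(x+y)=0\}.
\]
Let $\bar c_{k+j}=\E[\rank J^B_{k+j}(x^{k+j})\mid B,x]$.
Given $B$ and $x$, the later points of Step 2 are independent of $Y$.
The conditional entropy of $x^{k+D}$ is at most the logarithm of the size of its support, so
\[
\log_q|\Omega|\ge\sum_{j=0}^{D-1}(2^jN-\bar c_{k+j}).
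\]

By Hensel's lemma, every assignment of values in $\fm$ to the variables outside $\Pi$ extends to exactly one $y\in\fm^N$ for which $x+y$ satisfies the equations in $I$.
So there are $q^{(2^D-1)(N-\rho)}$ such vectors $y$, and they include all of $\Omega$.
If $z$ is uniform in $\fm^N$, padded with zeros outside $B$, then $z+\phi(z)$ is uniform among them.
Writing $g^B$ for the components of $g$ that belong to $B$, we obtain
\begin{equation}\label{eq:jets}
\Pr_z[g^B(z)=0]\ge q^{-u},\qquad\text{where }u=\sum_{j=0}^{D-1}(\bar c_{k+j}-2^j\rho).
\end{equation}

Write $z=\sum_{\emptyset\ne A\subseteq[D]}\eta_Az^A$, with the $z^A\in\F^N$ independent and uniform.
Let $\Gamma(z)$ be the coefficient of $\eta_1\cdots\eta_D$ in $g^B(z)$.
It is a sum, over the set partitions of $[D]$, of multilinear functions of the vectors $z^A$ indexed by the parts.
Call the term of the partition into singletons $\Gamma_0(z^{\{1\}},\dots,z^{\{D\}})$, and regard it as a tensor of order $d$.
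Every other term omits some $z^{\{j\}}$.

Let $w$ be a uniform vector indexed by the equations of $f^B_k$.
Fix the $z^A$ with $|A|\ge2$, apply \eqref{eq:box} to the arguments $z^{\{1\}},\dots,z^{\{D\}},w$, and then average. This gives
\[
q^{-u}\le\Pr_z[\Gamma(z)=0]=\E_{z,w}\chi(\langle w,\Gamma(z)\rangle)\le\bias(\Gamma_0)^{2^{-d}}.
\]
Thus $\ar(\Gamma_0)\le2^du$.
If we restrict each $z^{\{j\}}$ to the variables $(j,\cdot,\emptyset)$ and $w$ to the equations $(\cdot,\emptyset)$, then $\Gamma_0$ becomes $T'[B]$.
So $\ar(T'[Y])\le\ar(T'[B])\le2^du$.
Finally, \eqref{eq:flat} and \eqref{eq:loss} give $\E u\le2^dr/L$.

\textbf{Part (iii).}
Consider a reference experiment in which $B\sim\mu_\gamma$, the point $x$ is uniform on the variables of $f_k^B$, and Step 3 is unchanged.
The true law of $(B,x,Y)$ has relative entropy $h_k\ln q\le3^Kr\ln q$ with respect to the reference law.

In the reference experiment the coordinates are independent.
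Each is uncolored with probability $1-d\gamma$, and lies in $Y_j$ with probability $\gamma\zeta'$, where $\zeta'=\zeta q^{-2^k}$.
In both cases $x$ vanishes at that coordinate.
So given $(X,x)$, the box $Y$ has law $\mu_\beta$ on the coordinates outside $X$, with
\[
\beta=\frac{\gamma\zeta'}{1-d\gamma+d\gamma\zeta'}\le\gamma.
\]
The chain rule now gives (iii).
\end{proof}

One round controls the residual only away from $B$.
We therefore run $d+1$ rounds on disjoint boxes, so that every entry avoids one of them.

\begin{lemma}\label{lem:halve}
There is $q_0=q_0(d)$ such that, if $q\ge q_0$, then for every $T:[n]^d\to\F_q$ there is a tensor $T^*$ with
\[
\pr(T-T^*)\le C_{d,q}\,r(T)\qquad\text{and}\qquad r(T^*)\le r(T)/2.
\]
\end{lemma}
\begin{proof}
Let $r=r(T)$; we may assume $r>0$.
Let $a$ be the constant of Theorem~\ref{thm:incoh}.
We choose parameters in this order.
First, $L=\lceil8(d+1)^{d+1}4^da\rceil$.
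Next, $q_0$ is such that \eqref{eq:large} holds for all $q\ge q_0$.
Last, $\xi=1/(8(d+1)^{d+1}3^K\ln q)$.

Color $[n]$ uniformly at random with $d(d+1)$ colors.
This partitions $[n]$ into boxes $B^0,\dots,B^d$, each with law $\mu_\gamma$.
Run Construction~\ref{con:round} on each $B^t$, with the $k$ of Lemma~\ref{lem:round}, obtaining $X^t\subseteq B^t$ and a residual $T'_t$.
Apply Theorem~\ref{thm:incoh} to $T'_t$ on the coordinates outside $X^t$, with the conditional law from part (iii).
Call the resulting set $W_t$, and put $T''_t=T'_t\sm(X^t\cup W_t)$.
The bounds of that theorem are linear in $s$ and $m$, so Lemma~\ref{lem:round} gives
\[
\E|W_t|\le Cr,\qquad \E r(T''_t)\le\frac{a4^dr}{L}+\xi3^Kr\ln q\le\frac{r}{4(d+1)^{d+1}}.
\]

Split $[n]^d$ into $(d+1)^d$ product blocks according to which $B^t$ contains each index.
For each block, pick a $t$ such that the block does not use $B^t$, and let $T^*$ equal $T''_t$ on that block. Then
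\[
r(T^*)\le(d+1)^d\sum_tr(T''_t),\qquad
\pr(T-T^*)\le(d+1)^d\sum_t\big(\pr(T-T'_t)+d|W_t|\big).
\]
So $\E r(T^*)\le r/4$ and $\E\pr(T-T^*)\le Cr$.
By Markov's inequality, with probability at least $1/6$ we have both $r(T^*)\le r/2$ and $\pr(T-T^*)\le3Cr$.
\end{proof}

We can now prove the completion theorem.
We state it with an averaged hypothesis, which Section~\ref{sec:poly} needs.
Theorem~\ref{thm:tensor} follows at once.

\begin{theorem}\label{thm:averaged}
Let $d\ge2$, $0<\beta\le1/d$ and $T:[n]^d\to\F_q$.
If $\E_{B\sim\mu_\beta}\bias(T[B])\ge q^{-s}$, then $T$ has a completion of partition rank at most $C_{d,q,\beta}\,s$.
\end{theorem}
\begin{proof}
We first show that every $T$ has a completion of partition rank at most $Cr(T)$.
Suppose $q\ge q_0$, and iterate Lemma~\ref{lem:halve}.
The partition ranks of the subtracted tensors are bounded by a geometric series with sum $Cr(T)$.
If a tensor has a nonzero multilinear entry, a random box contains that entry with probability $\gamma^d$.
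The value of $r$ on such a tensor is therefore at least a positive constant depending on $d$ and $q$.
So after finitely many iterations the remainder has no nonzero multilinear entry, and the sum of the subtracted tensors is a completion.

If $q<q_0$, pass to an extension $\F'$ of degree $e$, with $e$ least such that $q^e\ge q_0$.
Expand all arguments in a basis of $\F'$ over $\F$.
The trace of the form $T[B]$ becomes a sum of $e^d$ scalar multiples of $T[B]$ composed with $\F$-linear maps.
Hence the analytic rank of $T[B]$ over $\F'$ is at most $e^{d-1}$ times its analytic rank over $\F$.
Complete $T$ over $\F'$, and apply to each entry an $\F$-linear map $\F'\to\F$ that fixes $\F$.
The result is a completion over $\F$, and each product in the decomposition has become a sum of at most $e$ products.

Now assume the hypothesis of the theorem.
Shrinking a box cannot lower the bias, so we may assume $\beta\le\gamma$.
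Let $\nu(B)$ be proportional to $\mu_\beta(B)\bias(T[B])$. Then
\[
\KL(\nu\|\mu_\beta)+(\ln q)\E_{B\sim\nu}\ar(T[B])=-\ln\E_{B\sim\mu_\beta}\bias(T[B])\le s\ln q.
\]
Theorem~\ref{thm:incoh} with $\xi=1$ gives $W$ with $|W|\le Cs$ and $r(T\sm W)\le Cs$.
Complete $T\sm W$, and add back $T-(T\sm W)$, which has partition rank at most $d|W|$.
\end{proof}

\section{Biased Polynomials over Restricted Alphabets}\label{sec:poly}

We now deduce Theorem~\ref{thm:poly}.
The case $|S|=1$ is trivial, so let $\sigma=|S|-1\ge1$.
A polynomial is \emph{reduced} if its degree in each variable is at most $\sigma$.
Its \emph{width} is the largest number of distinct variables in one of its monomials.
Reducing modulo the polynomials $\prod_{s\in S}(x_i-s)$ preserves the values on $S^n$, and raises neither degree nor width.

A nonconstant univariate polynomial $h$ of degree at most $\sigma$ is nonconstant on $S$.
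There are finitely many pairs $(S,h)$, so there is $\kappa=\kappa(p)\in(0,1)$ such that all of them satisfy
\begin{equation}\label{eq:gap}
|\E_{y\in S}\omega^{h(y)}|^2\le1-\kappa.
\end{equation}

Let $P$ be reduced, of width $m\ge2$.
For $b\in[\sigma]^m$, let $T_b$ be the tensor of order $m$ whose multilinear entry $T_b(i_1,\dots,i_m)$ is the coefficient of $x_{i_1}^{b_1}\cdots x_{i_m}^{b_m}$ in $P$.
Its other entries are zero.

\begin{lemma}\label{lem:decouple}
If $P$ has bias at least $\eps$ on $S^n$, then $\E_{B\sim\mu_{\kappa/m}}\bias(T_b[B])\ge\eps^{2^m}$ for every $b$.
\end{lemma}
\begin{proof}
Fix a partition of $[n]$ into $V_1,\dots,V_m$, and apply \eqref{eq:box} to these $m$ groups of variables.
Only monomials with exactly one variable in each group survive. So
\[
\eps^{2^m}\le\E\omega^{\Lambda(u_1,\dots,u_m)}.
\]
Here $\Lambda$ is the tensor with entry $T_b(i_1,\dots,i_m)$ at $((i_1,b_1),\dots,(i_m,b_m))$.
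The vector $u_j$ has an independent block $(y^e-y'^e)_{e\in[\sigma]}$ for each $i\in V_j$, where $y,y'$ are independent and uniform in $S$.

By \eqref{eq:gap}, the nontrivial Fourier coefficients of a block lie in $[0,1-\kappa]$.
Compare a block that is uniform on $\F_p^\sigma$ with probability $\kappa$, and zero otherwise.
Its nontrivial Fourier coefficients all equal $1-\kappa$.
When the other arguments are fixed, the expectation over $u_j$ is a product of one Fourier coefficient per block.
So replacing the blocks of $u_j$ by blocks of the second kind does not decrease it.

After doing this for $j=1,\dots,m$, the expectation is the mean bias of $\Lambda$ on the sets $B_j\times[\sigma]$, where $B_j$ keeps each element of $V_j$ with probability $\kappa$.
This tensor contains $T_b[B]$ as a subtensor, so $\E\bias(T_b[B])\ge\eps^{2^m}$.
Finally, average over a uniformly random partition.
\end{proof}

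\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We may assume that $P$ is reduced, and we induct on its width $m\le d$.

If $m\le1$, then $P$ is a constant plus a sum of univariate polynomials $x_ih_i(x_i)$.
By independence and \eqref{eq:gap}, only $O(\log\frac1\eps)$ of them are nonzero.
Since $d\ge2$, each is a product of the required kind.

Let $m\ge2$.
By Lemma~\ref{lem:decouple} and Theorem~\ref{thm:averaged}, each $T_b$ has a completion $\widetilde T_b$ of partition rank $O(\log\frac1\eps)$.
Since $m\le d<p$, we may form
\[
Q=\frac1{m!}\sum_{\substack{b\in[\sigma]^m\\ b_1+\dots+b_m\le d}}\ \sum_{i_1,\dots,i_m\in[n]}\widetilde T_b(i_1,\dots,i_m)\,x_{i_1}^{b_1}\cdots x_{i_m}^{b_m}.
\]
The multilinear entries reproduce exactly the monomials of $P$ that have $m$ distinct variables.
So $P-Q$ has width less than $m$.
The decompositions of the $\widetilde T_b$ give $Q=\sum_{l\le\ell}G_lH_l$ with $\ell=O(\log\frac1\eps)$.
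Each factor has width less than $m$ and degree less than $d$, and $\deg G_l+\deg H_l\le d$.

Apply the identity $\omega^{yy'}=p^{-1}\sum_{s,t\in\F_p}\omega^{sy+ty'-st}$ to each of the $\ell$ products.
By the triangle inequality, there are $s_l,t_l\in\F_p$ for which
\[
P'=P-Q+\sum_l(s_lG_l+t_lH_l-s_lt_l)
\]
has bias at least $\eps p^{-\ell}=\eps^{O(1)}$ on $S^n$.
It has degree at most $d$ and width less than $m$.
By induction, it has the required form with $O(\log\frac1\eps)$ products.
Since $P=P'+\sum_l(G_l-t_l)(H_l-s_l)$, so does $P$.
\end{proof}

\begin{thebibliography}{DEFM22}\small
\bibitem[AKZ21]{AKZ21} K. Adiprasito, D. Kazhdan, T. Ziegler. On the Schmidt and analytic ranks for trilinear forms. Preprint, 2021.
\bibitem[BC22]{BC22} J. Bri\"et, D. Castro-Silva. Random restrictions of high-rank tensors and polynomial maps. Preprint, 2022.
\bibitem[CM22]{CM22} A. Cohen, G. Moshkovitz. Structure vs.\ randomness for bilinear maps. \emph{Discrete Analysis}, 2022.
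\bibitem[CM23]{CM23} A. Cohen, G. Moshkovitz. Partition and analytic rank are equivalent over large fields. \emph{Duke Math. J.}, 2023.
\bibitem[DEFM22]{DEFM22} J. Draisma, R. Eggermont, A. Farooq, L. Meier. Image closure of symmetric wide-matrix varieties. arXiv:2212.12458.
\bibitem[GK22]{GK22} W. T. Gowers, T. Karam. Equidistribution of high-rank polynomials with variables restricted to subsets of $\F_p$. Preprint, 2022.
\bibitem[GT09]{GT09} B. Green, T. Tao. The distribution of polynomials over finite fields, with applications to the Gowers norms. \emph{Contrib. Discrete Math.}, 2009.
\bibitem[GW11]{GW11} W. T. Gowers, J. Wolf. Linear forms and higher-degree uniformity for functions on $\F_p^n$. \emph{Geom. Funct. Anal.}, 2011.
\bibitem[Jan20]{Jan20} O. Janzer. Polynomial bound for the partition rank vs the analytic rank of tensors. \emph{Discrete Analysis}, 2020.
\bibitem[Kar22]{Kar22} T. Karam. High-rank subtensors of high-rank tensors. Preprint, 2022.
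\bibitem[KL08]{KL08} T. Kaufman, S. Lovett. Worst case to average case reductions for polynomials. \emph{FOCS}, 2008.
\bibitem[KLP]{KLP} D. Kazhdan, A. Lampert, A. Polishchuk. Schmidt rank and singularities. \emph{Ukrainian Math. J.}
\bibitem[Lam24]{Lam24} A. Lampert. Slice rank and analytic rank for trilinear forms. Preprint, 2024.
\bibitem[Lov19]{Lov19} S. Lovett. The analytic rank of tensors and its applications. \emph{Discrete Analysis}, 2019.
\bibitem[LVZ06]{LVZ06} A. Leykin, J. Verschelde, A. Zhao. Newton's method with deflation for isolated singularities of polynomial systems. \emph{Theoret. Comput. Sci.}, 2006.
\bibitem[Mar96]{Mar96} K. Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.}, 1996.
\bibitem[Mil19]{Mil19} L. Mili\'cevi\'c. Polynomial bound for partition rank in terms of analytic rank. \emph{Geom. Funct. Anal.}, 2019.
\bibitem[MZ22]{MZ22} G. Moshkovitz, D. G. Zhu. Quasi-linear relation between partition and analytic rank. Preprint, 2022.
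\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[SW15]{SW15} T. Schramm, B. Weitz. Symmetric tensor completion from multilinear entries and learning product mixtures over the hypercube. arXiv:1506.03137.
\end{thebibliography}

\appendix

\section{Obtaining Incoherence by Deleting Coordinates}\label{app:incoh}

Here we prove Theorem~\ref{thm:incoh}.
We raise the density of the random box one mode at a time.
The first lemma handles a single mode, by recursing on slices.

\begin{lemma}\label{lem:mode}
Let $T$ be a tensor on $V_1\times\dots\times V_d$ with $d\ge2$, and let $0<\beta<1$.
For $H\subseteq V_d$, write $T|_H$ for the restriction of the last mode to $H$.
Put $b(T)=-\log_q\E_H\bias(T|_H)$, where $H$ contains each index independently with probability $\beta$.
Then there is $W\subseteq V_d$ with
\[
|W|\le C_{d,q,\beta}\,b(T)\qquad\text{and}\qquad\ar(T|_{V_d\sm W})\le a\,b(T).
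\]
\end{lemma}
\begin{proof}
Write $T_u=T(u,\cdot,\dots,\cdot)$ for a slice.
The definition of $b$ also makes sense for a vector, where it equals $\log_q\frac1{1-\beta}$ times the number of nonzero entries.

Draw $H$ and uniform $x_1,\dots,x_{d-1}$.
Let $\mathcal E$ be the event that $T(x_1,\dots,x_{d-1},\cdot)$ vanishes on $H$, so that $\Pr[\mathcal E]=q^{-b(T)}$.
For any random variable $Z$,
\[
\E\big[-\log_q\Pr[\mathcal E\mid Z]\ \big|\ \mathcal E\big]\le b(T),
\]
because the difference of the two sides is the relative entropy, in base $q$, of $Z$ given $\mathcal E$ with respect to $Z$.
For $Z=x_1$, the quantity inside is $b(T_{x_1})$.
For $Z=(H,x_2,\dots,x_{d-1})$, it is the codimension of the subspace of those $x_1$ for which $\mathcal E$ holds.
Given this $Z$ and $\mathcal E$, the vector $x_1$ is uniform on that subspace.
Adding the two inequalities, we find a subspace $U$ with
\[
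\codim U+\bar b\le2b(T),\qquad\text{where }\bar b=\E_{u\in U}b(T_u).
\]

Suppose $d=2$.
Let $W$ be the set of $i$ for which $u\mapsto T_u(i)$ is not identically zero on $U$.
Each such entry is nonzero with probability at least $1/2$, so $|W|\le C\bar b$.
The matrix $T|_{V_2\sm W}$ vanishes on $U$, so its rank is at most $2b(T)$.

Suppose $d\ge3$.
By induction, each $u\in U$ has a set $W_u$ with $|W_u|\le C'b(T_u)$ and $\ar(T_u|_{V_d\sm W_u})\le a'b(T_u)$. Let
\[
W=\{i:\ \Pr_{u\in U}[i\in W_u]\ge1/(2C')\},
\]
so that $|W|\le2C'^2\bar b$.
Draw $u,u'$ independently and uniformly from $U$, and split $V_d\sm W$ into three parts.
\begin{itemize}
\item On the indices outside $W_u$, the slice $T_u$ has expected analytic rank at most $a'\bar b$.
\item On the indices in $W_u$ but outside $W_{u'}\cup W_{u+u'}$, we use $T_u=T_{u+u'}-T_{u'}$. The expected analytic rank is at most $2a'\bar b$.
\item Every other index lies in $W_u\cap W_{u'}$ or $W_u\cap W_{u+u'}$.
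Each of $u'$ and $u+u'$ is independent of $u$.
So the expected number of these indices is at most $2\cdot\frac1{2C'}\E|W_u|\le\bar b$.
\end{itemize}
Thus $\E_u\ar(T_u|_{V_d\sm W})\le(3a'+1)\bar b$.
We also have $\bias(T|_{V_d\sm W})\ge q^{-\codim U}\E_u\bias(T_u|_{V_d\sm W})$.
By Jensen's inequality, $\ar(T|_{V_d\sm W})\le\codim U+(3a'+1)\bar b\le(6a'+2)b(T)$.
\end{proof}

The set that Lemma~\ref{lem:mode} deletes will depend on the other modes of the random box.
The next two lemmas remove this dependence.
A box $B'$ \emph{misses} a coordinate of $B$ if it does not give that coordinate the same color.

\begin{lemma}\label{lem:cover}
Let $B,B^0,\dots,B^d$ be boxes, and let $W$ contain every coordinate of $B$ that is missed by at least two of the $B^t$.
Then $\ar(T[B\sm W])\le(d+1)^d\sum_t\ar(T[B^t])$.
\end{lemma}
\begin{proof}
Divide the coordinates of $B\sm W$ into classes $0,\dots,d$, so that a coordinate of class $t$ can be missed only by $B^t$.
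This splits $T[B\sm W]$ into $(d+1)^d$ product blocks.
Each block avoids some class $t$, and is then a subtensor of $T[B^t]$.
\end{proof}

We need one consequence of the general hypercontractivity theorem \cite[Chapter 10]{OD14}.
Let $\pi$ be a distribution on a finite set.
Draw $B\sim\pi^n$, and obtain $B'$ by resampling each coordinate independently with probability $1/2$.
There is $c=c(\pi)>0$, independent of $n$, such that every function $h$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:sse}
\E[h(B)h(B')]\le(\E h)^{1+c}.
\end{equation}

\begin{lemma}\label{lem:common}
Let $B\sim\mu_{\beta_1,\dots,\beta_d}$ with $0<\beta_j\le\gamma$, and let $\xi>0$.
Let $W$ be a random set, jointly distributed with $B$, such that $\E|W|\le m$ and $\E\ar(T[B\sm W])\le s$.
Then there is a fixed set $W^*$ with
\[
|W^*|\le Cm\qquad\text{and}\qquad\E\ar(T[B\sm W^*])\le as+\xi m,
\]
where $C$ depends on $d$, $\xi$ and the $\beta_j$.
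\end{lemma}
\begin{proof}
Let $p_i=\Pr[i\in W]$ and $W^*=\{i:p_i\ge\delta\}$, for a small $\delta>0$ to be chosen. Then $|W^*|\le m/\delta$.

Let $H$ be an independent uniformly random subset of $[n]$, and let $B_H$ be the part of $B\sm W^*$ inside $H$.
We claim that
\[
\E\ar(T[B\sm W^*])\le(2d)^d\E\ar(T[B_H]).
\]
To see this, give the coordinates independent uniform labels in $[2d]$.
This splits the subtensor into $(2d)^d$ product blocks.
The labels used by a given block lie in some fixed set of $d$ labels, and the coordinates with those labels form a uniformly random subset of $[n]$.

Let $B^0,\dots,B^d$ agree with $B$ on $H$ and be resampled independently outside $H$.
Independently for each $t$, draw $W^t$ from the conditional law of $W$ given that the box is $B^t$.
Apply Lemma~\ref{lem:cover} to $B_H$ and the boxes $B^t\sm W^t$, paying $1$ for each coordinate that is missed twice:
\[
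\E\ar(T[B_H])\le(d+1)^{d+1}s+\sum_{t<t'}\sum_{i\notin W^*}\Pr[i\in W^t\cap W^{t'}].
\]
By \eqref{eq:sse} with $h(B)=\Pr[i\in W\mid B]$, each probability is at most $p_i^{1+c}\le\delta^cp_i$.
So the double sum is at most $\binom{d+1}2\delta^cm$.
Choose $\delta$ with $(2d)^d\binom{d+1}2\delta^c\le\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incoh}]
\textbf{Step 1: From $\nu$ to $\mu_\beta$.}
We use Marton's coupling \cite{Mar96} to build $B\sim\mu_\beta$ together with $B^0,\dots,B^d\sim\nu$, one coordinate at a time.
Let $\pi$ be the law of one coordinate under $\mu_\beta$, where we count ``uncolored'' as a color.
At the current coordinate, let $\nu_t$ be the conditional law under $\nu$ given the earlier colors of $B^t$.
Draw the color $e\sim\pi$ for $B$.
Independently for each $t$, the box $B^t$ copies $e$ with probability $\min(1,\nu_t(e)/\pi(e))$.
Otherwise it draws a color from the law proportional to $(\nu_t-\pi)_+$.
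The color of $B^t$ then has law $\nu_t$.

For $t\ne t'$, the conditional probability that neither $B^t$ nor $B^{t'}$ copies $e$ is
\[
\sum_e\pi(e)\Big(1-\frac{\nu_t(e)}{\pi(e)}\Big)_+\Big(1-\frac{\nu_{t'}(e)}{\pi(e)}\Big)_+\le\KL(\nu_t\|\pi)+\KL(\nu_{t'}\|\pi).
\]
Here we used $yy'\le(y^2+y'^2)/2$ and $\frac12(1-y)_+^2\le y\ln y-y+1$.
Let $W$ be the set of coordinates at which at least two boxes fail to copy.
The chain rule gives $\E|W|\le d(d+1)m$, and Lemma~\ref{lem:cover} gives $\E\ar(T[B\sm W])\le(d+1)^{d+1}s$.
By Lemma~\ref{lem:common}, for any $\xi'>0$ we may delete a fixed set of at most $Cm$ coordinates, after which
\[
\E_{B\sim\mu_\beta}\ar(T[B])\le s_0:=as+\xi'm.
\]

\textbf{Step 2: From $\mu_\beta$ to $\mu_\gamma$.}
Suppose that $\E\ar(T[B])\le s_{j-1}$ when the first $j-1$ colors have density $\gamma$ and the others have density $\beta$.
Condition on the sets $B_l$ with $l\ne j$, and let $V$ be the set of coordinates outside them.
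Then $B_j$ contains each element of $V$ independently, with a fixed probability in $(0,1)$.

Apply Lemma~\ref{lem:mode} to the subtensor with index set $V$ in mode $j$ and $B_l$ in each other mode, treating mode $j$ as the last.
By Jensen's inequality, its value of $b$ is at most the conditional expectation of $\ar(T[B])$.
We obtain a random set $W\subseteq V$ with $\E|W|\le Cs_{j-1}$, such that the subtensor with $V\sm W$ in mode $j$ has expected analytic rank at most $as_{j-1}$.

Now redraw $B_j\subseteq V$ so that color $j$ has overall density $\gamma$.
The new box satisfies $\E\ar(T[B\sm W])\le as_{j-1}$.
Apply Lemma~\ref{lem:common} with its parameter $\xi$ set to $1/C$.
After deleting a fixed set of at most $Cs_{j-1}$ coordinates, the expected analytic rank is at most $s_j:=as_{j-1}$, where $a$ still depends only on $d$.

After stages $j=1,\dots,d$, we have deleted at most $C(s+m)$ coordinates in all.
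The remaining tensor has $r\le s_d\le a(s+\xi'm)$.
Taking $\xi'=\xi/a$ finishes the proof.
\end{proof}

\end{document}
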